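\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[english]{babel}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sb}{\overline\Sigma}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Positive solutions in convex cones are radial]{Positive solutions in convex cones are radial, even for nonradial weights}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the symmetry theorems of Gidas--Ni--Nirenberg and of Serrin hold in every open convex cone of $\R^n$, with Neumann conditions on the boundary of the cone, and for every locally Lipschitz nonlinearity.
The equation may contain any homogeneous weight satisfying the concavity condition of Cabr\'e, Ros-Oton, and Serra.
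Neither the cone nor the weight has to be smooth or to have any symmetry.
As a consequence, we classify all positive solutions of the critical Sobolev equation in these cones, with no energy assumption.
For wedges and constant weight, the Gidas--Ni--Nirenberg theorem is due to Berestycki and Pacella (1989).

\vskip 1\baselineskip

\noindent{\sc R\'esum\'e.}
Nous d\'emontrons les th\'eor\`emes de sym\'etrie de Gidas--Ni--Nirenberg et de Serrin dans tout c\^one convexe ouvert de $\R^n$, avec conditions de Neumann sur le bord du c\^one, pour toute non-lin\'earit\'e localement lipschitzienne et tout poids homog\`ene v\'erifiant une condition de concavit\'e.
Nous en d\'eduisons la classification des solutions positives de l'\'equation de Sobolev critique, sans hypoth\`ese d'\'energie.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the radial symmetry found in isoperimetric problems in convex cones is not a privilege of minimizers: it is shared by all positive solutions of the basic semilinear problems.

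Throughout, $n\geq2$ and $\Sigma\subset\R^n$ is an open convex cone with vertex at the origin.
The weight $w$ is continuous in $\Sb$, positive in $\Sigma$, and homogeneous of degree $\alpha\geq0$. We assume that
\begin{equation}\label{weight}
w\equiv1\ \text{ if }\alpha=0,\qquad w^{1/\alpha}\text{ is concave if }\alpha>0,
\end{equation}
and we write
\[D=n+\alpha,\qquad Lu=w^{-1}\operatorname{div}(w\nabla u).\]

Cabr\'e, Ros-Oton, and Serra \cite{CRS1,CRS2} discovered that centered balls solve the isoperimetric problem in $(\Sigma,w)$, although the problem has in general no symmetry at all. The case $w\equiv1$ is due to Lions and Pacella \cite{LP}.
By rearrangement, it follows that many variational problems for $-Lu=f(u)$ have radial minimizers.
In $\R^n$ much more is true. By the theorems of Serrin \cite{Se}, Gidas--Ni--Nirenberg \cite{GNN,GNN2}, and Caffarelli--Gidas--Spruck \cite{CGS}, positive solutions are radial whether they minimize or not.
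These theorems rest on the method of moving planes, and hence on reflections, which a general cone does not admit.
We prove that they hold nevertheless.

Let $V$ be a relatively open subset of $\Sb$. We say that $-Lu=h$ \emph{in $V$} if $u\in C(V)\cap H^1_{\rm loc}(V\cap\Sigma)$, the function $|\nabla u|^2w$ is integrable on compact subsets of $V$, and
\begin{equation}\label{weak}
\int_\Sigma\nabla u\cdot\nabla\eta\,w\,dx=\int_\Sigma h\,\eta\,w\,dx
\end{equation}
for all $\eta\in C^\infty_c(\R^n)$ with $\Sb\cap\operatorname{supp}\eta\subset V$.
This includes the Neumann condition $w\,\partial_\nu u=0$ on $V\cap\partial\Sigma$.
In all the statements, $f:[0,\infty)\to\R$ is an arbitrary locally Lipschitz function.

\begin{thm}\label{ball}
Let $u\in C(\Sb\cap\overline{B_1})$ satisfy
\[-Lu=f(u)\ \text{ in }\Sb\cap B_1,\qquad u>0\ \text{ in }\Sigma\cap B_1,\qquad u=0\ \text{ on }\Sb\cap\partial B_1.\]
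Then $u$ is a strictly decreasing function of $|x|$.
\end{thm}

In the whole cone one has to allow for translations by vectors in the linear space $\Sb\cap(-\Sb)$, which preserve both $\Sigma$ and $w$. This space is $\{0\}$ if $\Sb$ contains no line.

\begin{thm}\label{entire}
Let $-Lu=f(u)$ in $\Sb$, with $u>0$ in $\Sigma$ and $u(x)\to0$ as $|x|\to\infty$.
Assume that $f$ is nonincreasing near $0$ or, more generally, that
\begin{equation}\label{infty}
\limsup_{|x|\to\infty}\ |x|^2\sup_{0\leq s<u(x)}\frac{f(u(x))-f(s)}{u(x)-s}<\frac14.
\end{equation}
Then $u$ is a strictly decreasing function of $|x-a|$, for some $a\in\Sb\cap(-\Sb)$.
\end{thm}

We will prove both theorems with the origin removed from all the sets in their hypotheses. Thus $u$ may have an arbitrary singularity at the vertex. This leads to the following result, in which nothing is assumed at infinity.

\begin{cor}\label{critical}
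Let $D>2$. If $-Lu=u^{\frac{D+2}{D-2}}$ in $\Sb$ and $u>0$ in $\Sigma$, then
\begin{equation}\label{bubble}
u(x)=\left(\frac{\sqrt{D(D-2)}\;t}{t^2+|x-a|^2}\right)^{\frac{D-2}2}
\end{equation}
for some $t>0$ and $a\in\Sb\cap(-\Sb)$.
\end{cor}

Our last result concerns Serrin's overdetermined problem. As in the isoperimetric problem, the domain is now the unknown.

\begin{thm}\label{serrin}
Let $u\in C(\Sb)$ be nonnegative, and assume that $\Omega=\{u>0\}$ is nonempty, bounded, and connected. Let $\Gamma=\overline\Omega\setminus\Omega$.
Suppose that $-Lu=f(u)$ in $\Omega$, and that $|\nabla u|$ equals a constant $c>0$ on $\Gamma$, in the sense that
\begin{equation}\label{over}
\bigl||\nabla u(x)|-c\bigr|\leq C\dist(x,\Gamma)\qquad\text{for }x\in\Omega\cap\Sigma.
\end{equation}
Then $\Omega=\Sb\cap B_r(a)$ for some $a\in\Sb$ and $r>0$, and $u$ is a strictly decreasing function of $|x-a|$ in $\Omega$.
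Moreover, $\Sigma$ coincides in $B_r(a)$ with a cone with vertex $a$, and $a\cdot\nabla w=0$ a.e. in $\Omega$.
\end{thm}

Condition \eqref{over} holds if $\nabla u$ is bounded, is Lipschitz near $\Gamma$, and has length $c$ on $\Gamma$.
The last sentence of the theorem says that the center can differ from the vertex only if, inside the ball, the cone and the weight are homogeneous about $a$ too. Half balls on a flat face, with $w\equiv1$, are an example.

To appreciate the statements, consider the weights $x_1^{A_1}\cdots x_n^{A_n}$ in an orthant. When the $A_i$ are nonnegative integers, solutions lift to solutions of $-\Delta u=f(u)$ in $\R^D$, and the classical theorems apply. No such reduction is available for other exponents, or for $w\equiv1$ in a general convex cone of $\R^3$.

Let us describe what was known.
Berestycki and Pacella \cite{BP} proved Theorem \ref{ball} for $w\equiv1$ when $\Sigma$ is a planar angle or a wedge.
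To our knowledge, the case of a general convex cone in dimension $n\geq3$ had remained open since then, even for $w\equiv1$.
An argument of Lions \cite{L}, developed in \cite{S}, deduces symmetry from the isoperimetric inequality and the Pohozaev identity. It applies in cones, as observed in \cite[Section 1.4]{CRS2} and carried out with weights by Dipierro, Poggesi, and Valdinoci \cite{DPV}. However, it needs $f\geq0$, and for general such $f$ it treats the $p$-Laplacian only when $p=D$. For the operator $L$, this means $n=2$ and $w\equiv1$. On the other hand, that argument allows discontinuous $f$ and anisotropic operators, which we do not consider.

For solutions of finite energy, the classification \eqref{bubble} goes back to Lions, Pacella, and Tricarico \cite{LPT} and to Ciraolo, Figalli, and Roncoroni \cite{CFR}. Ciraolo and Polvara \cite{CP} treat radial weights without the energy assumption, under a restriction on the dimension.
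Serrin's problem in convex cones was solved by Pacella and Tralli \cite{PT} for $w\equiv1$ and constant $f$, under different regularity assumptions. All these results use integral identities that are specific to the nonlinearity.

Neither of our two convexity hypotheses can be dropped. There are nonradial positive solutions in some nonconvex cones \cite{CPP}. Even for the radial weight $|x|^\alpha$ in $\R^n$ with $\alpha>0$, which violates \eqref{weight}, the critical equation has nonradial solutions; see \cite{FS}, and \cite{FLZ} for the corresponding isoperimetric threshold.

\section{A maximum principle for pairs of points}

Instead of reflecting the solution, we compare its values at two arbitrary points $x\neq y$ of the cone. Set
\[d=|x-y|,\qquad e=\frac{x-y}{|x-y|},\qquad \mu=\mu(x,y)=\frac{|x|^2-|y|^2}{2|x-y|}=x\cdot e-\frac d2 .\]
The hyperplane bisecting $x$ and $y$ is $\{z\cdot e=\mu\}$. The reflection in it is
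\[Tz=Rz+2\mu e,\qquad\text{where }R=I-2e\otimes e.\]
If $z\cdot e>\mu$, the pair $(z,Tz)$ has the same $e$ and $\mu$ as $(x,y)$. For $\lambda>0$ let
\[\PP_\lambda=\{(x,y)\in\Sb\times\Sb\,:\,x\neq y,\ \mu(x,y)\geq\lambda\}.\]
Note that $|x|>\lambda$ and $|x|>|y|$ on $\PP_\lambda$.

Working in $\PP_\lambda$ amounts to moving at once all the planes at distance at least $\lambda$ from the vertex.
The point is that the Neumann condition and the drift $\nabla\log w$ do not change $|x|^2-|y|^2$, by homogeneity, and can only decrease $|x-y|$, by convexity. Hence they can only increase $\mu$.

Maximum principles with doubled variables are classical; see \cite{IL,AC}. Moving the two points as mirror images is the analytic form of the reflection coupling of Lindvall and Rogers \cite{LR}. The closest precedent that we know is the work of Pascu and Gageonea \cite{PG} on the Neumann heat kernel of a ball, where the mirror also moves away from the origin. We also borrow the use of narrow domains from \cite{BN}, and Bony's proof of the propagation of maxima \cite{B}.

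\subsection{Preliminaries}

By \eqref{weight}, $\log w$ is concave in $\Sigma$ and $w(x+\xi)\geq w(x)$ for $x,\xi\in\Sb$. Hence $b=\nabla\log w$ is locally bounded in $\Sigma$, and at points of differentiability
\begin{equation}\label{b}
b(x)\cdot x=\alpha,\qquad b(x)\cdot\xi\geq0\ \ (\xi\in\Sb),\qquad (b(x)-b(y))\cdot(x-y)\leq0 .
\end{equation}
Since $w$ is locally bounded and monotone in $n$ independent directions, $\nabla w$ is integrable on bounded subsets of $\Sigma$.

In \eqref{weak} we may use any $\eta\in C_c(V)\cap H^1_{\rm loc}(\Sigma)$ with $\int|\nabla\eta|^2w<\infty$. Indeed, translations by vectors of $\Sigma$ are contractions of $L^2(\Sigma,w\,dx)$. Thus $\eta$ is the limit in energy of the smooth functions $\int\eta(\cdot+\varepsilon\xi)\rho(\xi)\,d\xi$, where $\rho\geq0$ is a mollifier supported in $\Sigma$.

Our right-hand sides $h$ will always be continuous in $V\cap\Sigma$ and bounded near each point of $V$. Since $w$ is locally Lipschitz in $\Sigma$, interior regularity \cite[Chapter 8]{GT} gives $u\in C^1\cap H^2_{\rm loc}$ in $V\cap\Sigma$, and $\Delta u=-h-b\cdot\nabla u$ a.e.\ there.
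No regularity up to $\partial\Sigma$ will be needed, thanks to the following lemma.

\begin{lem}\label{bdry}
Let $-Lu=h$ in $V$, let $x_0\in V\cap\partial\Sigma$, and let $\varphi$ be $C^2$ near $x_0$. If $u+\varphi$ has a local maximum at $x_0$ relative to $\Sb$, then $x_0+\tau\nabla\varphi(x_0)\notin\Sigma$ for all $\tau>0$.
\end{lem}

\begin{proof}
Suppose that $x_0+\tau\nabla\varphi(x_0)\in\Sigma$. Let $l$ be affine, with $|\nabla l|=1$, $l(x_0)=0$, and $l\geq0$ in $\Sigma$. Set
\[\psi=\varphi-\varepsilon l+kl^2-|x-x_0|^2 .\]
We choose first $\varepsilon>0$ small, then $k$ large, and then a small ball $B$ centered at $x_0$, so that in $B\cap\Sb$
\[x+\tau\nabla\psi(x)\in\Sigma,\qquad \Delta\psi\geq\frac\alpha\tau+\sup_{B\cap\Sigma}|h|,\qquad kl\leq\varepsilon .\]
By the last condition we may also assume that $x_0$ is the only maximum point of $u+\psi$ in $\overline B\cap\Sb$.

The first condition gives $b\cdot\nabla\psi\geq-\alpha/\tau$, by \eqref{b}. It also gives $\partial_\nu\psi\leq0$ a.e.\ on $B\cap\partial\Sigma$, since $x\cdot\nu=0$ there. By the divergence theorem and \eqref{weak},
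\[\int_\Sigma\nabla(u+\psi)\cdot\nabla\eta\,w\leq\int_\Sigma(h-\Delta\psi-b\cdot\nabla\psi)\,\eta\,w\leq0\]
for all test functions $\eta\geq0$ supported in $B$. Take $\eta=(u+\psi-s)_+$ in $B$, with $s$ slightly less than the maximum. Then $\eta$ is constant in $B\cap\Sigma$. This is absurd, since $\eta(x_0)>0$ and $\eta$ vanishes near $\partial B$.
\end{proof}

\subsection{The maximum principle}

We call a $C^2$ function $\phi(x,y)$, defined near some pair of distinct points, \emph{admissible} if there are continuous functions $\gamma_1,\gamma_2$, and $\gamma_3\geq0$ such that, for $x,y\in\Sb$,
\begin{equation}\label{adm}
\nabla_x\phi-\gamma_1x-\gamma_3(y-x)\in\Sb,\qquad \nabla_y\phi-\gamma_2y-\gamma_3(x-y)\in\Sb .
\end{equation}
Given such coefficients, we set
\[\nabla^*\phi=\nabla_x\phi+R\nabla_y\phi,\qquad \A\phi=\Delta_z\bigl[\phi(z,Tz)\bigr]\Big|_{z=x}+\alpha(\gamma_1+\gamma_2).\]
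Here $T$ is the reflection of the pair $(x,y)$, and it is kept fixed when differentiating. Note that $\nabla^*\phi$ is the gradient of $\phi(z,Tz)$ at $z=x$.

Sums of admissible functions are admissible. So is $F(\phi)$ if $F$ is $C^2$ with $F'\geq0$ on the range of $\phi$, and then
\[\A F(\phi)=F'(\phi)\,\A\phi+F''(\phi)\,|\nabla^*\phi|^2 .\]
All our test functions are built from the following four.
\begin{itemize}
\item[(a)] A radial function $g(|x|)$ or $g(|y|)$, for which $\A g=g''+(D-1)g'/r$.
\item[(b)] $-|x-a|^2$ or $-|y-a|^2$, with $a\in\Sb$. On these, $\A$ takes the value $-2D$.
\item[(c)] $-d$, with $\gamma_3=1/d$. We have $\A(-d)=0$ and $|\nabla^*d|=2$.
\item[(d)] $\mu$, in the region where $\mu>0$. Indeed,
\[\nabla_x\mu=\frac{x-\mu e}d,\qquad\nabla_y\mu=-\frac{y-\mu e}d,\]
so that $\gamma_1=-\gamma_2=1/d$ and $\gamma_3=\mu/d^2$. Since $\mu(z,Tz)$ is constant, $\A\mu=0$ and $\nabla^*\mu=0$.
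\end{itemize}

When $u$ is given only away from the vertex, we always set $u(0)=\liminf_{x\to0}u(x)$.

\begin{prop}\label{two}
Let $u\geq0$ satisfy $-Lu=h$ in $V\setminus\{0\}$, and let $\phi$ be admissible. Suppose that
\[W(x,y)=u(x)-u(y)+\phi(x,y)\]
has a finite local maximum, relative to $\PP_\lambda$, at $p_0=(x_0,y_0)\in V\times V$.
Then there are pairs $(x_j,y_j)\in\Sigma\times\Sigma$ converging to $p_0$, with $u(y_j)\to u(y_0)$ and
\begin{equation}\label{main}
\A\phi(p_0)\leq h(x_j)-h(y_j)+o(1).
\end{equation}
In particular, if $h=f(u)$, then
\begin{equation}\label{mainf}
\A\phi(p_0)\leq f(u(x_0))-f(u(y_0)).
\end{equation}
If the equation holds in all of $V$, we have in addition, for some $m_j\geq0$,
\begin{equation}\label{grad}
\begin{split}
\nabla u(x_j)&=-\nabla_x\phi(p_0)-m_j(x_j-\mu_je_j)+o(1),\\
\nabla u(y_j)&=\phantom{-}\nabla_y\phi(p_0)-m_j(y_j-\mu_je_j)+o(1),
\end{split}
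\end{equation}
where $\mu_j$ and $e_j$ correspond to the pair $(x_j,y_j)$.
\end{prop}

\begin{proof}
Let $K$ be a compact neighborhood of $p_0$ in $V\times V$ on which $x\neq y$ and $\mu>0$, and such that $p_0$ maximizes $W$ in $K\cap\PP_\lambda$. On $K$, the function $W$ is upper semicontinuous.
Let $\Phi(y)=|y|^{2-D}$ if $D>2$, and $\Phi(y)=-\log|y|$ if $D=2$. Choose $\hat x_j,\hat y_j\in\Sigma\setminus\{0\}$ converging to $x_0,y_0$, and then $\delta_j\downarrow0$, so that
\[u(\hat y_j)\to u(y_0),\qquad j\bigl(\lambda-\mu(\hat x_j,\hat y_j)\bigr)_+^3\to0,\qquad\delta_j\Phi(\hat y_j)\to0 .\]
Consider the admissible function
\[\phi_j=\phi-j(\lambda-\mu)_+^3-|x-\hat x_j|^4-|y-\hat y_j|^4-\delta_j\Phi(y).\]
We omit the last term if the equation holds in all of $V$. By (a), (b), and (d),
\begin{equation}\label{Aj}
\A\phi_j=\A\phi-4(D+2)\bigl(|x-\hat x_j|^2+|y-\hat y_j|^2\bigr).
\end{equation}

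Let $p_j=(x_j,y_j)$ maximize $u(x)-u(y)+\phi_j$ in $K$. If the term with $\Phi$ is present, then $y_j\neq0$.
Comparing with $(\hat x_j,\hat y_j)$, we see that the maximum is at least $W(p_0)-o(1)$. Hence every limit point $(x,y)$ of $p_j$ lies in $\PP_\lambda$ and satisfies
\[W(x,y)-|x-x_0|^4-|y-y_0|^4\geq W(p_0).\]
It follows that $p_j\to p_0$ and $W(p_j)\to W(p_0)$. In particular, $u(y_j)\to u(y_0)$.

Fix $j$ large. If $x_j\in\partial\Sigma$, then $x_j\neq\hat x_j$, and \eqref{adm} gives
\[\nabla_x\phi_j(p_j)\in\R x_j+\Sb+4|x_j-\hat x_j|^2\hat x_j\subset\R x_j+\Sigma .\]
Thus $x_j+\tau\nabla_x\phi_j(p_j)\in\Sigma$ for small $\tau>0$, contrary to Lemma \ref{bdry}. The same argument applies to $y_j$ and $-u$. Hence $x_j,y_j\in\Sigma$, and
\begin{equation}\label{first}
\nabla u(x_j)=-\nabla_x\phi_j(p_j),\qquad\nabla u(y_j)=\nabla_y\phi_j(p_j).
\end{equation}
This proves \eqref{grad}.

Now let $T$ be the reflection of the pair $p_j$. The function $u(z)-u(Tz)+\phi_j(z,Tz)$ has a local maximum at $x_j$. Therefore its Laplacian, which is a.e.\ equal to
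\[-h(z)+h(Tz)-b(z)\cdot\nabla u(z)+b(Tz)\cdot\nabla u(Tz)+\Delta_z[\phi_j(z,Tz)],\]
has no positive essential lower bound in any neighborhood of $x_j$.
We let $z\to x_j$ along a sequence on which this expression has nonpositive upper limit, and on which $b(z)\to b_1$ and $b(Tz)\to b_2$. Using \eqref{first}, we find that at $p_j$
\[\Delta_z[\phi_j(z,Tz)]+b_1\cdot\nabla_x\phi_j+b_2\cdot\nabla_y\phi_j\leq h(x_j)-h(y_j).\]
By \eqref{b} and \eqref{adm}, with the coefficients of $\phi_j$,
\[\begin{split}
b_1\cdot\nabla_x\phi_j+b_2\cdot\nabla_y\phi_j&\geq\alpha(\gamma_1+\gamma_2)-\gamma_3(b_1-b_2)\cdot(x_j-y_j)\\
&\geq\alpha(\gamma_1+\gamma_2).
\end{split}\]
Thus $\A\phi_j(p_j)\leq h(x_j)-h(y_j)$, and \eqref{main} follows from \eqref{Aj}.
\end{proof}

\section{The contact set}

The three theorems fit in the following setting, which we assume from now on:
\begin{equation}\label{setting}
\begin{gathered}
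u\geq0\text{ is continuous in }\Sb\setminus\{0\}\text{ and tends to }0\text{ at infinity},\\
\Omega=\{u>0\}\text{ is nonempty and connected},\\
-Lu=f(u)\text{ in }\Omega\setminus\{0\}.
\end{gathered}
\end{equation}
In Theorem \ref{ball} we extend $u$ by zero. Since $u$ is lower semicontinuous, $\Omega$ is relatively open in $\Sb$. Since $\Sigma$ is convex and $n\geq2$, the open set $\Omega^\circ=(\Omega\cap\Sigma)\setminus\{0\}$ is connected too.

We first note that
\begin{equation}\label{uc}
\{\nabla u\neq0\}\text{ is dense in }\Omega^\circ .
\end{equation}
Indeed, if $u$ equals a constant $k>0$ in an open set, then $f(k)=0$. Hence $v=u-k$ satisfies $|\Delta v|\leq C(|v|+|\nabla v|)$ locally in $\Omega^\circ$. By unique continuation \cite[Section 17.2]{H}, an $H^2_{\rm loc}$ solution of such an inequality in a connected open set cannot vanish in an open subset unless it vanishes identically. So $u$ takes only the values $0$ and $k$ in $\Sb\setminus\{0\}$, which contradicts \eqref{setting}.

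We say that $u$ is \emph{$\lambda$-monotone} if
\[u(x)\leq u(y)\qquad\text{for all }(x,y)\in\PP_\lambda .\]
In this section we study the pairs at which equality holds.

To a pair $(x,y)\in\PP_\lambda$ we associate the convex set
\[G=G(x,y)=\{z\in\Sb\,:\,Tz\in\Sb,\ z\cdot e>\mu\}.\]
It contains $x$, and its interior is dense in it. To see the latter, it suffices to find one interior point. If $z=x-\frac d4e+\xi$ with $\xi\in\Sigma$ small, then both $z$ and $Tz$ lie in $[x,y]+\xi\subset\Sigma$, as required.

\begin{lem}\label{strong}
Let $u$ be $\lambda$-monotone, let $-Lu=f(u)$ in $V\setminus\{0\}$, and let
\[Z=\{(x,y)\in\PP_\lambda\cap(V\times V)\,:\,u(x)=u(y)\}.\]
\begin{itemize}
\item[(i)] If $q$ is admissible and $q|_Z$ has a local maximum at $p_0\in Z$, then $\nabla^*q(p_0)=0$.
\item[(ii)] Let $(x,y)\in Z$ and $z\in G(x,y)$. If the segments $[x,z]$ and $[y,Tz]$ lie in $V$, then $(z,Tz)\in Z$.
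\end{itemize}
\end{lem}

\begin{proof}
Since $u(x)-u(y)$ is nonpositive and upper semicontinuous on $\PP_\lambda$, the set $Z$ is relatively closed in $\PP_\lambda\cap(V\times V)$.

(i) Write $p_0=(x_0,y_0)$. Subtracting $q(p_0)+|x-x_0|^4+|y-y_0|^4$ from $q$, we may assume that $q(p_0)=0$ and $q<0$ in $(Z\cap K)\setminus\{p_0\}$, where $K$ is a small compact neighborhood of $p_0$ in $\PP_\lambda$.
Fix $k>0$, and let $p_\varepsilon$ maximize
\[u(x)-u(y)+\varepsilon\bigl(\exp(kq)-1\bigr)\]
in $K$. The maximum is nonnegative. Hence, at $p_\varepsilon$,
\[q\geq0\qquad\text{and}\qquad0\leq u(y)-u(x)\leq\varepsilon\exp(kq).\]
It follows that $p_\varepsilon\to p_0$ as $\varepsilon\downarrow0$. For small $\varepsilon$, \eqref{mainf} then gives
\[k^2|\nabla^*q(p_\varepsilon)|^2+k\,\A q(p_\varepsilon)\leq\Lambda,\]
where $\Lambda$ is the Lipschitz constant of $f$ in $[0,u(x_0)+1]$. We let $\varepsilon\to0$ and then $k\to\infty$.

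(ii) Let $\zeta=z-x$, and for $0\leq s\leq1$ let
\[p(s)=(x_s,y_s)=(x+s\zeta,\,y+sR\zeta),\qquad g(s)=\dist(p(s),Z)^2.\]
The set of $s$ for which $p(s)\in Z$ is closed and contains $0$. Let $s_0$ belong to it. For $s$ close to $s_0$, the distance is attained at some $p'=(x',y')\in Z$, with linear reflection $R'$. Since $x_s,y_s\in\Sb$, we may apply (i) to $q(p)=-|p-p(s)|^2$. This gives $(x_s-x')+R'(y_s-y')=0$. Hence, at the points where the Lipschitz function $g$ is differentiable,
\[g'(s)\leq2(x_s-x')\cdot\zeta+2(y_s-y')\cdot R\zeta=2(y_s-y')\cdot(R-R')\zeta\leq Cg(s).\]
Here we used that $R$ is also the linear reflection of $p(s)$, so that $|R-R'|\leq C|p(s)-p'|$. By Gronwall's lemma, $p(s)\in Z$ for $s$ slightly larger than $s_0$. Thus $p(1)\in Z$.
\end{proof}

A single contact pair already determines the solution.

\begin{prop}\label{rigid}
Assume \eqref{setting}, and let $u$ be $\lambda$-monotone. Suppose that $u(x)=u(y)>0$ for some $(x,y)\in\PP_\lambda$, with direction $e$, and let $a=\lambda e$.
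Then $\Omega=\Sb\cap B_r(a)$ for some $r\in(0,\infty]$, and $u$ is a strictly decreasing function of $|z-a|$ in $\Omega$. Moreover,
\begin{equation}\label{axis}
a+se\in\Sb\qquad\text{for }|s|<r,
\end{equation}
$\Sigma$ coincides in $B_r(a)$ with a cone with vertex $a$, and $a\cdot\nabla w=0$ a.e.\ in $\Omega$.
\end{prop}

\begin{proof}
We use Lemma \ref{strong} with $V=\Omega$. If $(x,y)\in\PP_\lambda$ and $x\in\Omega$, then $y\in\Omega$ by monotonicity. Thus in (ii) it suffices to check that $[x,z]\subset\Omega$.

\emph{Step 1: the gradient.} Let $p_0=(x_0,y_0)\in Z$, with associated $e$, $\mu$, $T$, and $G$. By (ii), $(z,Tz)\in Z$ for all $z\in G$ near $x_0$.
Whenever $(z,Tz)\in Z$, the point $z$ maximizes $u$ in the set $\{\mu(\cdot,Tz)\geq\lambda\}$. If in addition $z\in\Sigma$, this gives
\begin{equation}\label{radial}
\nabla u(z)=-m(z)\,(z-\mu e),\qquad m(z)\geq0,
\end{equation}
with $m(z)=0$ if $\mu>\lambda$. By \eqref{uc}, we conclude that $\mu=\lambda$ on $Z$.

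\emph{Step 2: the direction $e$ is locally constant on $Z$.}
Take a small closed ball $B'$, close to $x_0$ and contained in the interior of $G$, on which $\nabla u\neq0$. If $p'\in Z$ is close enough to $p_0$ and has direction $e'$, then $B'\subset G(p')$. By (ii) and \eqref{radial}, the vectors $z-\lambda e$ and $z-\lambda e'$ are parallel for all $z\in B'$. Since $n\geq2$, this forces $e'=e$. Hence, near $p_0$,
\[Z=\{(z,Tz)\,:\,z\in G\}.\]

\emph{Step 3: contact pairs can be pulled apart.}
For small $\varepsilon>0$, consider the admissible function $q=\varepsilon(|x|^2-|y|^2)-|x-x_0|^2-|y-y_0|^2$. We have
\[q(z,Tz)=\text{const}-2|z-x_0-\varepsilon\lambda e|^2 .\]
By Step 2, $q|_Z$ has a local maximum at $(z,Tz)$, where $z$ is the point of $G$ nearest to $x_0+\varepsilon\lambda e$. By (i), $z=x_0+\varepsilon\lambda e$. Thus this point belongs to $G$.

From now on $e$ is the direction in the statement, $T$ is the reflection in $\{z\cdot e=\lambda\}$, and $Z_e$ is the set of pairs in $Z$ with direction $e$. If $(x,y)\in Z_e$, then $[x,y]\subset\Omega$, because $(x,z)\in\PP_\lambda$ for all $z\neq x$ in this segment. By (ii), by what we have just proved, and since $Z$ is relatively closed,
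\begin{equation}\label{pull}
(x+se,\,y-se)\in Z_e\qquad\text{for }-d/2<s<s^*,
\end{equation}
where $s^*>0$, and either $s^*=\infty$ or $x+s^*e\in\Sb\setminus\Omega$.

\emph{Step 4: the contact segments fill $\Omega$.}
Let $S\subset\Omega$ be the union of the open segments joining the pairs of $Z_e$. We show that $S$ is closed and open in $\Omega$, so that $S=\Omega$.

Let $z_j\in S$ converge to $z\in\Omega$. Suppose first that $z\cdot e\neq\lambda$. By \eqref{pull}, the points $z_j$ and $Tz_j$, suitably ordered, form a pair of $Z_e$. The common values $u(z_j)$ are bounded away from zero. Hence the limit pair is in $Z_e$, and $z\in S$ by \eqref{pull}.
Suppose now that $z\cdot e=\lambda$. Choose $s>0$ with $\Sb\cap B_{2s}(z)\subset\Omega$, and let $c_j=(z_j+Tz_j)/2$. By \eqref{pull}, $(c_j+se,c_j-se)\in Z_e$ for large $j$. Passing to the limit, we get $z\in S$ again.

Next, let $z$ lie in the open segment of $(x,y)\in Z_e$, and let $z'\in\Sb$ be close to $z$. Let $\zeta$ be the component of $z'-z$ orthogonal to $e$. The set of $t\in[0,1]$ such that $(x+t\zeta,y+t\zeta)\in Z_e$ is closed and contains $0$.
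Let $t<1$ belong to it. By \eqref{pull}, the corresponding segment can be prolonged at both ends within $\Sb$. The convex hull of this longer segment and $z'$ lies in $\Sb$, and contains $x+t'\zeta$ and $y+t'\zeta$ for all $t'$ slightly larger than $t$. By (ii), these $t'$ belong to the set too. Hence so does $t=1$, and $z'\in S$.

\emph{Step 5: conclusion.}
By Step 4, $T\Omega=\Omega$ and $u\circ T=u$ in $\Omega$. Since $T0=2a\neq0$, the function $u$ is continuous in $\Omega$ and $C^1$ in $\Omega\cap\Sigma$, even if these sets contain the origin. By symmetry and continuity, \eqref{radial} holds at all $z\neq a$ in $\Omega\cap\Sigma$, with $\mu e=a$.

Since $S=\Omega$, for $z\in\Omega$ and $|s|$ small we have
\[z+s(z-a)=(1+s)\Bigl(z-\frac{s\lambda}{1+s}\,e\Bigr)\in\Sb .\]
By convexity, it follows that
\begin{equation}\label{lines}
\begin{gathered}
\text{a line through $a$ that meets $\Sigma$ contains no point}\\
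\text{of $\Omega\cap\partial\Sigma$, except possibly $a$.}
\end{gathered}
\end{equation}
Take $z\in\Omega\cap\Sigma$ with $z\cdot e>\lambda$, and move it straight towards $a$. By \eqref{radial}, $u$ does not decrease, and by \eqref{lines} we do not leave $\Sigma$ before reaching $a$. Hence $a\in\Omega$.

Let $r=\dist(a,\Sb\setminus\Omega)\in(0,\infty]$, and let $\Sigma_a=\bigcup_{s>0}s(\Sigma-a)$, an open convex cone. By \eqref{lines}, $\Sigma$ coincides with $a+\Sigma_a$ in $B_r(a)$. The set $\Sigma_a\cap\partial B_1$ is connected. Hence \eqref{radial} and \eqref{uc} give $u=U(|z-a|)$ in $\Sb\cap B_r(a)$, with $U$ strictly decreasing.

If $r<\infty$, some point of $\Sb\cap\partial B_r(a)$ is not in $\Omega$. We may take it different from the origin, since otherwise $T0=2a$ is another such point. By continuity, $U(r^-)=0$. Thus $u$ vanishes on $\Sb\cap\partial B_r(a)$, and $\Omega=\Sb\cap B_r(a)$ because $\Omega$ is connected. Property \eqref{axis} follows from $a\in S$ and \eqref{pull}.

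Finally, let $\alpha>0$. By \eqref{b} and \eqref{radial}, the equation reads $\Delta u+f(u)=m\,(\alpha-a\cdot b)$ a.e. Both $u$ and $m$ are invariant under $T$. Hence $e\cdot b(z)=e\cdot b(Tz)$ for a.e.\ $z$ in the dense open set $\{\nabla u\neq0\}$. For such $z$, the concave function $\log w$ is affine on $[z,Tz]$. Since $w^{1/\alpha}$ is concave, $w$ is constant there. By continuity this holds for all $z\in\Omega$, and so $a\cdot\nabla w=0$.
\end{proof}

\section{Proof of the theorems}

We now move the planes. Let
\[\lambda^*=\inf\{\lambda>0\,:\,u\text{ is $\lambda$-monotone}\}\in[0,\infty].\]
If $\lambda^*=0$, then $u(x)\leq u(y)$ whenever $|x|>|y|$. By continuity and \eqref{uc}, $u$ is then a function of $|x|$ which is strictly decreasing where it is positive. So the three theorems hold in this case, with $a=0$.

If $0<\lambda^*<\infty$, then $u$ is $\lambda^*$-monotone. Indeed, $\mu(tx,ty)=t\mu(x,y)$, and we may let $t\downarrow1$. Our task is to find a contact pair with $x\neq y$.
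For this we use that, by (c), for $\kappa\geq0$,
\begin{equation}\label{sqrt}
\A\bigl(-\sqrt{d+\kappa}\,\bigr)=\frac{\sqrt{d+\kappa}}{(d+\kappa)^2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{ball}]
Clearly $\lambda^*\leq1$. Suppose that $\lambda^*>0$. Let $\Lambda\geq1$ be a Lipschitz constant for $f$ in $[0,\sup_{|x|\geq\lambda^*/2}u]$, and set
\[\kappa=\frac{\lambda^*}{4\sqrt\Lambda},\qquad\sigma_1=d+\kappa,\qquad\sigma_2=1-|x|^2+\kappa .\]
Let $\lambda^*/2\leq\lambda<\lambda^*$. Since $u$ is not $\lambda$-monotone, the function
\[\frac{u(x)-u(y)}{\sqrt{\min\{\sigma_1,\sigma_2\}}}\]
has a positive supremum $M$ in $\PP_\lambda\cap\{|x|\leq1\}$. It is upper semicontinuous and tends to $0$ as $d\to0$. Hence $M$ is attained at a pair $(x,y)$, and $|y|<|x|<1$.

Let $\sigma_i$ realize the minimum at this pair. Then $u(x)-u(y)-M\sqrt{\sigma_i}$ has a local maximum there. By \eqref{sqrt} if $i=1$, and by (a) and $|x|>\lambda$ if $i=2$, we have $\A(-\sqrt{\sigma_i})\geq\lambda^2\sigma_i^{-3/2}$. Thus \eqref{mainf} gives
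\[\frac{\lambda^2}{\sigma_i^2}\,\bigl(u(x)-u(y)\bigr)\leq\Lambda\bigl(u(x)-u(y)\bigr).\]
Hence $\sigma_i\geq2\kappa$, so that $d\geq\kappa$ and $|x|^2\leq1-\kappa$.

Letting $\lambda\uparrow\lambda^*$ along a sequence, we obtain a pair $(x,y)\in\PP_{\lambda^*}$ with $|x|<1$ and $u(x)\geq u(y)$, hence $u(x)=u(y)$.
By Lemma \ref{strong}(ii) with $V=\Sb\cap B_1$, we may move this pair slightly so that $x\in\Sigma$. Then $u(x)>0$, and Proposition \ref{rigid} applies.
By \eqref{axis}, $\lambda^*+r\leq1$. Since $|a|=\lambda^*>0$, the closed ball $\overline{B_r(a)}$ contains at most one point of $\partial B_1$. But it contains $\overline\Omega\supset\Sigma\cap\partial B_1$. This contradiction shows that $\lambda^*=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entire}]
Let $0<\lambda<\lambda^*$ and $0<\kappa\leq1$. Since $u\to0$ at infinity, the function $(u(x)-u(y))/\sqrt{d+\kappa}$ attains a positive maximum in $\PP_\lambda$. At a maximum pair, \eqref{mainf} and \eqref{sqrt} give
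\begin{equation}\label{hardy}
\frac1{(2|x|+1)^2}\leq\frac1{(d+\kappa)^2}\leq\frac{f(u(x))-f(u(y))}{u(x)-u(y)}.
\end{equation}
By \eqref{infty}, $|x|\leq R_0$ for some $R_0$ independent of $\lambda$ and $\kappa$. Since $|x|>\lambda$, we deduce that $\lambda^*\leq R_0$.

Suppose that $\lambda^*>0$. Take $\Lambda$ as in the previous proof, $\kappa=1/(2\sqrt\Lambda)$, and $\lambda\geq\lambda^*/2$. Then \eqref{hardy} gives $d\geq\kappa$. Letting $\lambda\uparrow\lambda^*$, we obtain a pair in $\PP_{\lambda^*}$ with $u(x)=u(y)$. By Lemma \ref{strong}(ii) with $V=\Sb$, we may assume that $u(x)>0$.
We apply Proposition \ref{rigid}. Since $\Omega$ is unbounded, $r=\infty$, and \eqref{axis} shows that $\pm a\in\Sb$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{critical}]
Let $p=\frac{D+2}{D-2}$. In the variables $s=\log|x|$ and $\theta=x/|x|$, and for $\hat u=|x|^{\frac{D-2}2}u$, the equation away from the vertex reads
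\[\iint\Bigl(\partial_s\hat u\,\partial_s\eta+\nabla_\theta\hat u\cdot\nabla_\theta\eta+\tfrac{(D-2)^2}4\,\hat u\,\eta-\hat u^p\eta\Bigr)w(\theta)\,d\theta\,ds=0 .\]
This is invariant under $s\mapsto-s$. Hence the Kelvin transform $v(x)=|x|^{2-D}u(x/|x|^2)$ solves $-Lv=v^p$ in $\Sb\setminus\{0\}$.
Since $u$ is bounded near the vertex, $v^{p-1}=O(|x|^{-4})$ at infinity, and \eqref{infty} holds. By Theorem \ref{entire}, $v$ is radial about some $a\in\Sb\cap(-\Sb)$.

If $a=0$, then $u$ is radial. If $a\neq0$, then $v$ is radial about a point where it satisfies the equation. In both cases, radial test functions show that the corresponding profile is continuous at $0$ and satisfies
\[r^{D-1}U'(r)=-\int_0^r\rho^{D-1}U(\rho)^p\,d\rho .\]
It is therefore determined by $U(0)$, and so it is one of the profiles in \eqref{bubble}. Finally, the Kelvin transform preserves the family \eqref{bubble}: it replaces $(t,a)$ by $(t,a)/(t^2+|a|^2)$.
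\end{proof}

In the overdetermined problem we must also keep the pairs away from $\Gamma$. We do so by a change of the dependent variable, which takes the place of Serrin's corner lemma.

\begin{proof}[Proof of Theorem \ref{serrin}]
By \eqref{over}, $u$ is Lipschitz in $\Sb$. We first show that
\begin{equation}\label{over2}
\bigl||\nabla u|-c\bigr|\leq C_0u\qquad\text{in }\Omega\cap\Sigma .
\end{equation}
It suffices to consider $x\in\Omega\cap\Sigma$ with $u(x)$ so small that $|\nabla u|>c/2$ in $\Sigma\cap\{0<u\leq u(x)\}$. Let $z$ minimize $u+\frac c2|\cdot-x|$ in $\Sb$. Then $u(z)\leq u(x)$. The point $z$ is not in $\Omega\cap\Sigma$, since there we would have $|\nabla u(z)|\leq c/2$. It is not in $\Omega\cap\partial\Sigma$ either, by Lemma \ref{bdry} applied to $-u$. Hence $u(z)=0$ and $\frac c2\dist(x,\Gamma)\leq u(x)$. This gives \eqref{over2}.

Let $k=1+C_0/c$, let $N$ be large, and define
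\[\beta(s)=k+\min\{Ns,1\},\qquad\psi'(s)=\exp\int_0^s\beta,\qquad\psi(0)=0,\qquad v=\psi(u).\]
Then
\[-Lv=P(u)-Q(u)|\nabla v|^2\ \text{ in }\Omega,\qquad\text{where }P=\psi'f,\quad Q=\beta/\psi'.\]
Below, $C$ denotes constants independent of $N$ and $\lambda$. In $[0,\max u]$ we have $1\leq\psi'\leq C$, $|P'|\leq C$, and $0<Q\leq C$. Also $|\nabla v|\leq C$, and
\begin{equation}\label{Q}
\frac{Q'}{\psi'}=\frac{\beta'-\beta^2}{(\psi')^2}\geq-C,\qquad\frac{Q'}{\psi'}\geq\frac N2\ \text{ in }(0,1/N).
\end{equation}
Moreover, by \eqref{over2} and the choice of $k$,
\begin{equation}\label{steep}
|\nabla v|\geq(c-C_0u)\exp(ku)>c\qquad\text{in }\Sigma\cap\{0<u<2/N\}.
\end{equation}

Since $\Omega$ is bounded, $\lambda^*<\infty$. Let $0<\lambda<\lambda^*$. The function $(v(x)-v(y))/\sqrt d$ attains a positive maximum $M$ in $\PP_\lambda$, at some pair $(x,y)$. We claim that, for a suitable $N$ independent of $\lambda$,
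\begin{equation}\label{claim}
u(x)>1/N\qquad\text{and}\qquad d\geq1/(CN).
\end{equation}
Granted this, we let $\lambda\uparrow\lambda^*$ and obtain a pair in $\PP_{\lambda^*}$ with $u(x)=u(y)>0$. The theorem then follows from Proposition \ref{rigid}.

\emph{Case 1: $u(y)>0$.}
Let $\delta=v(x)-v(y)$. We apply Proposition \ref{two} to $v$, with $V=\Omega$ and $\phi=-M\sqrt d$. The numbers $m_j$ in \eqref{grad} are bounded, because $|\nabla v|\leq C$. Along a subsequence, $\nabla v(x_j)$ and $\nabla v(y_j)$ converge to
\[\xi=\frac\delta{2d}\,e-m(x-\mu e)\qquad\text{and}\qquad\xi'=\frac\delta{2d}\,e-m(y-\mu e),\]
with $m\geq0$. These vectors have the same component orthogonal to $e$. Their components along $e$ are $\frac\delta{2d}-\frac{md}2$ and $\frac\delta{2d}+\frac{md}2$. Hence
\[|\xi'|^2-|\xi|^2=m\delta\qquad\text{and}\qquad m\leq C/d .\]
Now \eqref{main} and \eqref{sqrt} give
\[\frac\delta{d^2}\leq P(u(x))-P(u(y))-\bigl(Q(u(x))-Q(u(y))\bigr)|\xi|^2+Q(u(y))\,m\delta .\]
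Dividing by $\delta$, we obtain
\[\frac1{d^2}+\Theta\,|\xi|^2\leq C+\frac Cd,\qquad\text{where }\ \Theta=\frac{Q(u(x))-Q(u(y))}{\psi(u(x))-\psi(u(y))}.\]
By \eqref{Q}, $\Theta\geq-C$. Therefore $d\geq1/C$ and $\Theta|\xi|^2\leq C$. If $u(x)\leq1/N$, then \eqref{Q} and \eqref{steep} give $\Theta|\xi|^2\geq Nc^2/2$, which is impossible for large $N$. This proves \eqref{claim} in this case.

\emph{Case 2: $u(y)=0$.}
Since $u$ is Lipschitz, it suffices to show that $u(x)>1/N$. Suppose not.
Given $x'=x+\zeta\in\Sb$ with $\zeta$ small, let
\[y''=y+\zeta\ \text{ if }\zeta\cdot e\geq0,\qquad y''=y+R\zeta\ \text{ if }\zeta\cdot e<0 .\]
In both cases $\mu(x',y'')\geq\lambda$ and $|x'-y''|\leq d$. Let $y'$ be the point of $\Sb$ nearest to $y''$. The projection onto $\Sb$ is $1$-Lipschitz and fixes $0$, $x'$, and $y$. Hence
\[(x',y')\in\PP_\lambda,\qquad|x'-y'|\leq d,\qquad|y'-y|\leq|\zeta| .\]
By the maximality of $(x,y)$, and by \eqref{over2} near $y$,
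\[v(x')-v(x)\leq v(y')-v(y)\leq(c+o(1))\,|x'-x|\qquad\text{as }x'\to x .\]

On the other hand, by \eqref{steep} there is $c'>c$ such that $|\nabla v|>c'$ at all points of $\Sigma$ near $x$. We have just seen that $v(z)-c'|z-x|$ has a strict local maximum at $x$. Thus, for $\hat x\in\Sigma$ close to $x$ and $\varepsilon>0$ small, the function
\[v(z)-c'\sqrt{|z-\hat x|^2+\varepsilon}\]
has a local maximum at some $z\in\Omega$ close to $x$. By Lemma \ref{bdry}, $z\in\Sigma$. Then $|\nabla v(z)|\leq c'$, a contradiction. This completes the proof of \eqref{claim}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} B. Andrews, J. Clutterbuck, \emph{Proof of the fundamental gap conjecture}, J. Amer. Math. Soc. 24 (2011), 899--916.

\bibitem{BN} H. Berestycki, L. Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. 22 (1991), 1--37.

\bibitem{BP} H. Berestycki, F. Pacella, \emph{Symmetry properties for positive solutions of elliptic equations with mixed boundary conditions}, J. Funct. Anal. 87 (1989), 177--211.

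\bibitem{B} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969), 277--304.

\bibitem{CRS1} X. Cabr\'e, X. Ros-Oton, J. Serra, \emph{Euclidean balls solve some isoperimetric problems with nonradial weights}, C. R. Math. Acad. Sci. Paris 350 (2012), 945--947.

\bibitem{CRS2} X. Cabr\'e, X. Ros-Oton, J. Serra, \emph{Sharp isoperimetric inequalities via the ABP method}, J. Eur. Math. Soc. 18 (2016), 2971--2998.

\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989), 271--297.

\bibitem{CFR} G. Ciraolo, A. Figalli, A. Roncoroni, \emph{Symmetry results for critical anisotropic $p$-Laplacian equations in convex cones}, Geom. Funct. Anal. 30 (2020), 770--803.

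\bibitem{CPP} G. Ciraolo, F. Pacella, C. C. Polvara, \emph{Symmetry breaking and instability for semilinear elliptic equations in spherical sectors and cones}, J. Math. Pures Appl. 187 (2024).

\bibitem{CP} G. Ciraolo, C. C. Polvara, \emph{On the classification of extremals of Caffarelli--Kohn--Nirenberg inequalities}, arXiv:2410.09478.

\bibitem{DPV} S. Dipierro, G. Poggesi, E. Valdinoci, \emph{Radial symmetry of solutions to anisotropic and weighted diffusion equations with discontinuous nonlinearities}, Calc. Var. Partial Differential Equations 61 (2022).

\bibitem{FLZ} S. Fan, G.-D. Li, J. Zhang, \emph{Symmetry and symmetry breaking for the general-$p$ Caffarelli--Kohn--Nirenberg inequality}, arXiv:2611.38792.

\bibitem{FS} V. Felli, M. Schneider, \emph{Perturbation results of critical elliptic equations of Caffarelli--Kohn--Nirenberg type}, J. Differential Equations 191 (2003), 121--142.

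\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, \emph{Symmetry and related properties via the maximum principle}, Comm. Math. Phys. 68 (1979), 209--243.

\bibitem{GNN2} B. Gidas, W.-M. Ni, L. Nirenberg, \emph{Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$}, Adv. Math. Suppl. Stud. 7A (1981), 369--402.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{IL} H. Ishii, P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.

\bibitem{LR} T. Lindvall, L. C. G. Rogers, \emph{Coupling of multidimensional diffusions by reflection}, Ann. Probab. 14 (1986), 860--872.

\bibitem{L} P.-L. Lions, \emph{Two geometrical properties of solutions of semilinear problems}, Applicable Anal. 12 (1981), 267--272.

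\bibitem{LP} P.-L. Lions, F. Pacella, \emph{Isoperimetric inequalities for convex cones}, Proc. Amer. Math. Soc. 109 (1990), 477--485.

\bibitem{LPT} P.-L. Lions, F. Pacella, M. Tricarico, \emph{Best constants in Sobolev inequalities for functions vanishing on some part of the boundary and related questions}, Indiana Univ. Math. J. 37 (1988), 301--324.

\bibitem{PT} F. Pacella, G. Tralli, \emph{Overdetermined problems and constant mean curvature surfaces in cones}, Rev. Mat. Iberoam. 36 (2020), 841--867.

\bibitem{PG} M. N. Pascu, M. E. Gageonea, \emph{Monotonicity properties of the Neumann heat kernel in the ball}, J. Funct. Anal. 260 (2011), 490--500.

\bibitem{S} J. Serra, \emph{Radial symmetry of solutions to diffusion equations with discontinuous nonlinearities}, J. Differential Equations 254 (2013), 1893--1902.

\bibitem{Se} J. Serrin, \emph{A symmetry problem in potential theory}, Arch. Rational Mech. Anal. 43 (1971), 304--318.

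\end{thebibliography}

\end{document}
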